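\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defi}[lem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\bA}{\mathbb A}\newcommand{\bM}{\mathbb M}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cK}{\mathcal K}\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}

\title{Rigorous derivation of the equations of non-dilute suspensions\\
with evolving microstructure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

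\begin{abstract}
We consider $N$ neutrally buoyant rigid bodies of arbitrary smooth shapes moving
freely in a three-dimensional Navier--Stokes fluid, at a volume fraction that
stays fixed as $N\to\infty$. For locally periodic, well-prepared initial data, we
prove that the bodies do not collide and that every finite-energy weak solution
converges to the solution of a macroscopic system, as long as the latter is
smooth. In this system the viscosity is a tensor depending on a microstructure
that the flow transports and deforms. We also obtain Einstein's viscosity law for
the evolution problem at a small fixed volume fraction. The proof is a relative
entropy argument in which the viscous dissipation controls the distortion of the
array of bodies.
\end{abstract}

\section{Introduction}

A suspension of rigid particles in a Newtonian liquid flows, on large scales, like
a liquid of higher viscosity. For dilute spheres of volume fraction $\phi$,
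Einstein \cite{Ein} found the factor $1+\frac52\phi$. At finite concentration the
viscosity depends on how the particles are arranged, and the arrangement is
deformed by the flow. The two must then be found together. This coupling is the
subject of the present paper.

We work on a flat torus $\T=\R^3/G\Z^3$, with $\det G>0$. Let $K_1,\dots,K_m$ be
closures of bounded domains with smooth connected boundaries and centres of mass
at the origin. For $\ve=1/n$, $n\in\mathbb N$, the bodies are
\[
B_i(t)=X_i(t)+\ve\,O_i(t)K_\alpha,\qquad O_i(t)\in SO(3),\qquad
i=(k,\alpha)\in\Z^3\times\{1,\dots,m\},
\]
with $X_{k+nl,\alpha}=X_{k,\alpha}+Gl$ and $O_{k+nl,\alpha}=O_{k,\alpha}$ for
$l\in\Z^3$. Thus $\T$ contains $N=mn^3$ bodies, whose total volume does not depend
on $\ve$. The viscosity and the densities of both phases are equal to one. Write
$Du$ for the symmetric part of $\nabla u=(\partial_bu_a)_{a,b}$, and
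$\sigma^\ve=2Du^\ve-p^\ve I$. The motion obeys
\begin{equation}\label{micro}
\left\{\begin{aligned}
&\partial_tu^\ve+u^\ve\cdot\nabla u^\ve=\dv\sigma^\ve,\qquad \dv u^\ve=0
  \qquad\text{outside the bodies},\\
&u^\ve=\dot X_i+\dot O_iO_i^T(x-X_i)\qquad\text{in }B_i,\\
&\frac d{dt}\int_{B_i}u^\ve=\int_{\partial B_i}\sigma^\ve\nu,\qquad
 \frac d{dt}\int_{B_i}(x-X_i)\times u^\ve
 =\int_{\partial B_i}(x-X_i)\times\sigma^\ve\nu ,
\end{aligned}\right.
\end{equation}
where $\nu$ is the outer normal and $u^\ve$ is continuous across $\partial B_i$.

Our aim is to describe the limit $\ve\to0$ of \eqref{micro}. We first find it
formally. A \emph{microstructure} is a list $q=(F,(y_\alpha,R_\alpha)_{\alpha\le m})$,
with $\det F>0$, $y_\alpha\in\R^3$ and $R_\alpha\in SO(3)$, such that the sets
\[
K^q_\alpha+Fl,\qquad K_\alpha^q:=y_\alpha+R_\alpha K_\alpha,\qquad
l\in\Z^3,\quad 1\le\alpha\le m,
\]
are pairwise disjoint. Microstructures form a submanifold $\cQ$ of a Euclidean
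space. Suppose that near some point the suspension is such an array, shrunk by the
factor $\ve$, and is subjected to a traceless velocity gradient $L$ with symmetric
part $E$. Inertia is negligible at this scale. In the stretched variable $\xi$ the
velocity should therefore be $L\xi+\chi_{q,L}(\xi)$, where $\chi_{q,L}$ is the
mean-zero minimizer, on $\T_F=\R^3/F\Z^3$, in
\begin{equation}\label{defA}
\bA(q)E:E=\min\Big\{\frac1{\det F}\int_{\T_F}|E+D\chi|^2\ ;\quad \dv\chi=0,\quad
E+D\chi=0\text{ in each }K^q_\alpha\Big\}.
\end{equation}
This defines a symmetric map $\bA(q)\ge I$ on traceless symmetric matrices. On
$K_\alpha^q$ the velocity agrees with a rigid field $v_\alpha$. It moves the array
at the rate
\[
\bM(q)L:=\big(LF,\ (v_\alpha(y_\alpha),\ \nabla v_\alpha\,R_\alpha)_{\alpha\le m}\big),
\]
a vector tangent to $\cQ$. We thus expect a velocity $u(t,x)$ and a microstructure
$q(t,x)$ solving
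\begin{equation}\label{macro}
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=\dv\big(2\bA(q)Du\big),\qquad\dv u=0,\\
&\partial_tq+u\cdot\nabla q=\bM(q)\nabla u .
\end{aligned}\right.
\end{equation}

A model of this type was obtained by formal two-scale expansions by L\'evy and
Sanchez-Palencia \cite{LSP} in 1983; see also \cite{NK,AZB}. The rigorous theory
of effective viscosity has mostly dealt with the steady Stokes problem for a
\emph{given} configuration. In that setting Duerinckx and Gloria \cite{DG1,DG2}
proved homogenization at finite concentration, for random configurations as well,
and Einstein's formula is established in \cite{HM,NS,HW,GH}, among others.
Homogenization with a \emph{prescribed} motion of the microstructure is treated in
\cite{WP}. For freely moving particles, the results known to us require the volume
fraction to vanish in the limit. This is the case for sedimentation in Stokes flow
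\cite{JO,Hof,Mec} and for the Navier--Stokes results \cite{FRZ,BFRZ}. The closest
result is that of H\"ofer and Schubert \cite{HS}, who justify Einstein's correction
in the dynamics of inertialess spheres in Stokes flow when $\phi\log N\to0$.

We prove that \eqref{macro} is the limit of \eqref{micro}, with a rate, at any
volume fraction compatible with the initial arrangement. To our knowledge, this is
the first derivation of a macroscopic evolution equation for a three-dimensional
suspension of freely moving rigid bodies whose volume fraction does not vanish.

The main difficulty is geometric. Estimates for a given configuration degenerate
when bodies approach one another, and the energy inequality does not keep them
apart. Dilute theories propagate the minimal distance by summing pair interactions
in absolute value, which costs a factor $\phi\log N$. We use instead the relative
entropy method \cite{Daf,DiP,FK},
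by which Crevat, Faye and Filbet \cite{CFF} derived the nonlocal FitzHugh--Nagumo
system from a kinetic model with strong local interactions. They compare the solution with a smooth limit through a
quadratic relative entropy, and use the dissipation to bound the term that keeps
the macroscopic equations from being closed. Here the term to be bounded
is the stress created by misplaced
bodies. In \cite{CFF} the positions are frozen, so the corresponding discrepancy
is part of the data. Ours evolves, and we add it to the entropy, as Figalli and
Kang \cite{FK} do with a Wasserstein distance. The right measure turns out to be a
discrete $H^1$ norm of the displacements. It bounds the error in the stress, and
its time derivative is bounded by the square root of the dissipation.

Two classical tools complete the argument. One is the use of flux correctors
\cite{JKO}, adapted to rigid inclusions in \cite{DG2}. The other is Strang's
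device \cite{Str}, used for crystals in \cite{EM}, of raising the order of an
approximation until an inverse inequality gives pointwise control.

The theorem has limits that should be stated. It needs locally periodic initial
positions, although the pattern in a cell is arbitrary, and a well-prepared initial
velocity. It does not cover walls, stationary random configurations, or times after
the solution of \eqref{macro} loses smoothness or leaves $\cQ$.

Section \ref{sec:main} contains the statements. In Section \ref{sec:apriori} we
build a comparison field attached to the true bodies and estimate it. The relative
entropy argument is in Section \ref{sec:proof}. Two standard propositions are
proved in the appendices.

\section{Preliminaries and main result}\label{sec:main}

Functions on a torus are identified with periodic functions on $\R^3$. The
divergence of a tensor acts on its last index.

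\subsection{Weak solutions of the fluid--body system}

A field $\varphi\in H^1(\T)$ is \emph{admissible} at time $t$ if $\dv\varphi=0$ and
$D\varphi=0$ in every $B_i(t)$.

\begin{defi}\label{def:weak}
A weak solution of \eqref{micro} on $[0,T']$ consists of Lipschitz curves
$(X_i,O_i)$ and a divergence-free field
$u^\ve\in L^\infty(0,T';L^2(\T))\cap L^2(0,T';H^1(\T))$, related by the second line
of \eqref{micro}, with the following property. On each interval $[0,t_1]$ where the
bodies are disjoint, for almost every $t$ and for every Lipschitz field
$\varphi(t,x)$ that is admissible at all times,
\begin{gather}
\frac12\|u^\ve(t)\|_{L^2}^2+2\int_0^t\|Du^\ve\|_{L^2}^2
\le\frac12\|u_0^\ve\|_{L^2}^2,\label{energy}\\
\int u^\ve(t)\cdot\varphi(t)-\int u_0^\ve\cdot\varphi(0)
=\int_0^t\!\!\int u^\ve\cdot(\partial_t\varphi+u^\ve\cdot\nabla\varphi)
-2Du^\ve:D\varphi .\label{weak}
\end{gather}
\end{defi}

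This is the usual finite-energy notion. For the construction of such solutions we
refer to \cite{CST,DE,Fei}, where the setting is a bounded container. Our theorem
concerns every weak solution and uses nothing from these constructions.

\subsection{Classical solutions of the macroscopic system}

We need a cell problem slightly more general than \eqref{defA}. Let $\cV_q$ be the
space of divergence-free $\varphi\in H^1(\T_F)$ with $D\varphi=0$ in each
$K_\alpha^q$.

\begin{prop}\label{prop:cell}
Let $q\in\cQ$, let $P$ be a divergence-free polynomial field of degree at most two,
and let $h$ be a smooth matrix field on $\T_F$. There is a unique divergence-free
$\chi\in H^1(\T_F)$ with zero mean such that $P+\chi$ agrees with a rigid field
$v_\alpha$ on each $K_\alpha^q$ and
\[
\int_{\T_F}(2D\chi+h):\nabla\varphi=0\qquad\text{for all }\varphi\in\cV_q .
\]
Moreover,
\begin{equation}\label{potentials}
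\chi=\curl A,\qquad 2D\chi+h+\Lambda=\bar\sigma+\dv\Gamma .
\end{equation}
Here $A\in H^2(\T_F)$, the matrix $\bar\sigma$ is constant, and
$\Gamma\in H^1(\T_F)$ is skew in its last two indices. The field
$\Lambda\in L^2(\T_F)$ has the form $-\pi I+S$, with $S$ symmetric and supported in
the bodies. These objects can be chosen with two further properties.
\begin{enumerate}
\item[(i)] If $(q,P,h)$ depends smoothly on a finite-dimensional parameter $\mu$,
then so do $\bar\sigma$ and $v_\alpha$. The field $\chi$ is locally Lipschitz in
$(\mu,\xi)$, and $\chi,A,\Gamma$ are smooth in $(\mu,\xi)$ outside the bodies.
\item[(ii)] If $P=L\xi$ and $h=0$, then $\chi=\chi_{q,L}$ and
$\bar\sigma=2(\bA(q)-I)E$.
\end{enumerate}
\end{prop}

The proof is in Appendix \ref{app:cell}. In particular $\bA$ and $\bM$ are smooth
on $\cQ$. Together with \eqref{macro} we consider its perturbations
\begin{equation}\label{pert}
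\left\{\begin{aligned}
&\partial_tu'+u'\cdot\nabla u'+\nabla p'=\dv\big(2\bA'(q')Du'+\Sigma(t,x)\big),
\qquad\dv u'=0,\\
&\partial_tq'+u'\cdot\nabla q'=\bM'(q')\nabla u'+Z(t,x,q'),
\end{aligned}\right.
\end{equation}
with smooth coefficients, $\bA'\ge I$, and $\bM'$, $Z$ tangent to $\cQ$.

\begin{prop}\label{prop:macro}
For smooth data $u_0$ and $q_0:\T\to\cQ$ with $\dv u_0=0$, system \eqref{macro} has
a unique maximal smooth solution $(u,q)$ with values in $\R^3\times\cQ$. Suppose
that it exists on $[0,T]$. Let $\cK\subset\cQ$ be a compact neighbourhood of the
range of $q$, and let $s\ge3$. If the $C^{s+1}$ norm $\vartheta$ of
$(\bA'-\bA,\bM'-\bM,\Sigma,Z)$ over $[0,T]\times\T\times\cK$ is small enough, then
\eqref{pert} has a smooth solution on $[0,T]$ with the same data, $q'$ takes its
values in $\cK$, and
\[
\sup_{t\le T}\|(u'-u,q'-q)\|_{H^s}\le C\vartheta .
\]
\end{prop}

The proof, in Appendix \ref{app:macro}, uses only that $\bA$ and $\bM$ are smooth,
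that $\bA\ge I$, and that $\bM$ is tangent to the manifold of states.

\subsection{Main result}

Fix smooth data $(u_0,q_0)$, and a diffeomorphism $\Phi_0$ of $\R^3$ such that
\begin{equation}\label{Phi0}
\Phi_0(a+l)=\Phi_0(a)+Gl\quad(l\in\Z^3),\qquad F_0(\Phi_0(a))=\nabla\Phi_0(a),
\end{equation}
where $F_0$ is the first component of $q_0$. An exactly periodic array corresponds
to $\Phi_0(a)=Ga$ and a constant $q_0$. Let $\Phi$ solve
$\partial_t\Phi=u(t,\Phi)$, $\Phi(0)=\Phi_0$. Since $\dot F=\nabla u\,F$ along
trajectories, $F(t,\Phi)=\nabla\Phi$ at all times.

We call $z_k(t)=\Phi(t,\ve k)$ the \emph{nodes}. For $i=(k,\alpha)$, the predicted
centre of $B_i$, and the errors in its position and orientation, are
\[
Y_i=z_k+\ve y_\alpha(t,z_k),\qquad \delta_i=X_i-Y_i,\qquad
Q_i=O_i\,R_\alpha(t,z_k)^T .
\]
We measure them by
\begin{equation}\label{defe}
e_k^2=\sum_\alpha\big(|\delta_{k,\alpha}|^2+|Q_{k,\alpha}-I|^2\big)
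+\sum_{\alpha,\beta}\sum_{|l|\le1}\frac{|\delta_{k+l,\beta}-\delta_{k,\alpha}|^2}{\ve^2},
\qquad \|e\|^2=\ve^3\!\!\sum_{k\bmod n}\!\!e_k^2 .
\end{equation}
Finally, with $z_k=z_k(0)$, the initial corrector is
\[
\chi_0^\ve(x)=\chi_{q_0(z_k),\nabla u_0(z_k)}\Big(\frac{x-z_k}\ve\Big)
\qquad\text{for }x\in\Phi_0\big(\ve(k+[0,1)^3)\big).
\]

\begin{thm}\label{thm}
Let $(u,q)$ be a smooth solution of \eqref{macro} on $[0,T]$ whose data satisfy
\eqref{Phi0}. There are constants $c,C>0$ with the following property. Suppose that
\begin{equation}\label{hyp}
\theta:=\ve^2+\|e(0)\|+\|u_0^\ve-u_0-\ve\chi_0^\ve\|_{L^2}\le c\,\ve^{3/2}.
\end{equation}
Then, for every weak solution of \eqref{micro} on an interval
$[0,T']\subset[0,T]$, the bodies stay at least $c\ve$ apart, and
\begin{equation}\label{conv1}
\|u^\ve-u\|_{L^\infty(0,T';L^2)}
+\sup_{t,k,\alpha}|X_{k,\alpha}(t)-\Phi(t,\ve k)|\le C\ve .
\end{equation}
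The microstructure is described uniformly by $q$: for all $t,k,\alpha,\beta$ and
$|l|\le1$,
\begin{equation}\label{conv2}
|O_{k,\alpha}-R_\alpha|
+\Big|\frac{X_{k+l,\beta}-X_{k,\alpha}}\ve-(Fl+y_\beta-y_\alpha)\Big|
\le C\ve^{-3/2}\theta ,
\end{equation}
where $q$ is evaluated at $(t,\Phi(t,\ve k))$. If the bodies start at their
predicted positions and $\ve$ is small, there is an admissible $u_0^\ve$ for which
$\theta\le C\ve^2$.
\end{thm}

For small balls, the microstructure drops out of the first-order correction.

\begin{cor}[Einstein's law]\label{cor}
Let each $K_\alpha$ be the ball of radius $r$. Fix $u_0$, $\Phi_0$ and the initial
centres $y_\alpha$, in such a way that the points $y_\alpha+F_0l$ are distinct at
every $x$. Let $\phi_0=\frac{4\pi}3mr^3/\det F_0$ be the local volume fraction.
Assume that the Navier--Stokes solution issued from $u_0$ is smooth on $[0,T]$.
Then, for small $r$, both \eqref{macro} and
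\begin{equation}\label{einstein}
\partial_tu_E+u_E\cdot\nabla u_E+\nabla p_E=\dv\big((2+5\phi_E)Du_E\big),\quad
\dv u_E=0,\quad\partial_t\phi_E+u_E\cdot\nabla\phi_E=0,
\end{equation}
the latter with data $(u_0,\phi_0)$, have smooth solutions on $[0,T]$. Under
\eqref{hyp},
\[
\|u^\ve-u_E\|_{L^\infty(0,T';L^2)}\le C\|\phi_0\|_{L^\infty}^2+C_r\,\ve ,
\]
where $C$ depends neither on $r$ nor on $\ve$.
\end{cor}

\paragraph{Sketch of the proof of Theorem \ref{thm}.}
We cut the cell correctors into compactly supported, divergence-free pieces and
attach one piece rigidly to each true body. This gives an admissible field $U$
without any change of variables in \eqref{micro}. With correctors of two orders,
and after a modification of $(u,q)$ of size $\ve$, the residual of $U$ is
$O(\ve^2+\|e\|)$. A relative entropy estimate then gives
$\|u^\ve-U\|_{L^2}+\|e\|\le C\theta$. Since $e_k\le\ve^{-3/2}\|e\|$, no single body
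can leave its place, and this closes the argument. Correctors of the first order
alone would not reach the threshold $\ve^{3/2}$.

\section{A priori estimates}\label{sec:apriori}

Fix a compact neighbourhood $\cK\subset\cQ$ of the range of the microstructure in
Theorem \ref{thm}. Choose $\kappa>0$ so that the bodies of every $q\in\cK$ are at
least $5\kappa$ apart. Constants, including those in $O(\cdot)$, never depend on
$\ve$ or on the weak solution. We often omit the variable $t$.

\subsection{Localized correctors}\label{ss:local}

Let $\varsigma^0_\alpha$ be smooth, equal to $1$ within distance $\kappa$ of
$K_\alpha$ and to $0$ beyond distance $2\kappa$. Put
$\varsigma_\alpha(q,\xi)=\varsigma^0_\alpha(R_\alpha^T(\xi-y_\alpha))$. Take
$\omega\in C_c^\infty(\R^3)$ with $\sum_l\omega(\cdot-l)=1$, and define
\[
\eta_\alpha(q,\xi)=\varsigma_\alpha(q,\xi)
+\frac1m\,\omega(F^{-1}\xi)\Big(1-\sum_{l,\beta}\varsigma_\beta(q,\xi-Fl)\Big).
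\]
This function is smooth and compactly supported in $\xi$. It equals $1$ within
distance $\kappa$ of $K_\alpha^q$, and $0$ within distance $\kappa$ of every other
body of the array. Moreover $\sum_{l,\alpha}\eta_\alpha(q,\xi-Fl)=1$.

To data $(q,P,h)$ as in Proposition \ref{prop:cell} we associate the compactly
supported fields
\begin{equation}\label{psig}
\psi_\alpha=\curl(\eta_\alpha A),\qquad
g_\alpha=2D\psi_\alpha+\eta_\alpha\Lambda-\dv(\eta_\alpha\Gamma).
\end{equation}
By \eqref{potentials}, $\psi_\alpha-\eta_\alpha\chi$ and
$g_\alpha-\eta_\alpha(\bar\sigma-h)$ are sums of products of derivatives of
$\eta_\alpha$ with $\chi$, $A$, $\nabla A$ or $\Gamma$. These products are supported
away from the bodies. Hence $\psi_\alpha$ is Lipschitz and $g_\alpha$ is
\emph{smooth}, jointly in $\xi$ and the parameters. Summing \eqref{psig} over the
lattice gives
\begin{equation}\label{periodize}
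\sum_{l,\alpha}\psi_\alpha(\xi-Fl)=\chi(\xi),\qquad
\sum_{l,\alpha}g_\alpha(\xi-Fl)=\bar\sigma-h(\xi).
\end{equation}

\subsection{Expansion of the stress}

A \emph{state} is a smooth triple $(u,q,\Phi)$ such that $\dv u=0$, $q$ takes its
values in $\cK$, $\Phi$ is the flow of $u$ issued from $\Phi_0$, and
$F(t,\Phi)=\nabla\Phi$. A \emph{profile} is a family $g=(g_\alpha(t,z,\xi))_\alpha$
of vector or matrix fields, with $z\in\T$ and with support in a fixed ball in
$\xi$. For a real parameter $\tau$ near $0$, set
\[
\lambda^\tau(a,l)=\frac{\Phi(a+\tau l)-\Phi(a)}\tau,\qquad
\cP^\tau g(a,\xi)=\sum_{l,\alpha}
g_\alpha\big(\Phi(a+\tau l),\,\xi-\lambda^\tau(a,l)\big).
\]
The function $\lambda^\tau$ is smooth across $\tau=0$, with $\lambda^0=Fl$. Since
$\Phi$ is bi-Lipschitz, the sum has a bounded number of nonzero terms when $\xi$ is
bounded.

At each $(t,z)$, apply Proposition \ref{prop:cell} and \eqref{psig} to $q(t,z)$,
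$P^1=\nabla u(t,z)\xi$ and $h=0$. Denote the results by $\chi^1$, $v^1_\alpha$,
$\bar\sigma^1$, $\psi^1$, $g^1$. Thus $\bar\sigma^1=2(\bA(q)-I)Du$. Define
\[
H^\tau(a,\xi)=\cP^\tau g^1(a,\xi)-\bar\sigma^1(\Phi(a)+\tau\xi),\qquad
h(\Phi(a),\xi)=\partial_\tau H^\tau(a,\xi)\big|_{\tau=0}.
\]

\begin{lem}\label{lem:stress}
The field $h(z,\cdot)$ is $F(z)\Z^3$-periodic. Let $\chi^2$, $v^2_\alpha$,
$\bar\sigma^2$, $\psi^2$, $g^2$ be associated with $q(z)$,
$P^2=\frac12\nabla^2u(z)[\xi,\xi]$ and $h(z,\cdot)$. Then $\bar\sigma^2$ and
$v_\alpha^2$ are smooth functions of $(q,\nabla q,\nabla u,\nabla^2u)$, and for
bounded $\xi$,
\begin{equation}\label{stress}
\cP^\tau(g^1+\tau g^2)(a,\xi)=\bar\sigma^1(\Phi(a)+\tau\xi)
+\tau\bar\sigma^2(\Phi(a))+O(\tau^2).
\end{equation}
The constant depends only on $\cK$, the bound on $\xi$, and finitely many
derivatives of the state.
\end{lem}

\begin{proof}
By \eqref{periodize}, $H^0$ vanishes identically. The relation
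$\lambda^\tau(a,l+l')=\lambda^\tau(a,l')+\lambda^\tau(a+\tau l',l)$ gives
\[
H^\tau\big(a,\xi+\lambda^\tau(a,l')\big)=H^\tau(a+\tau l',\xi).
\]
Differentiate at $\tau=0$. The derivatives of $H^0$ in $a$ and $\xi$ vanish, so
$h(z,\xi+Fl')=h(z,\xi)$. Explicitly,
\[
h=\sum_{l,\alpha}\Big[(Fl\cdot\nabla_z)g^1_\alpha
-\tfrac12\big((Fl\cdot\nabla_z)Fl\big)\cdot\nabla_\xi g^1_\alpha\Big](z,\xi-Fl)
-\xi\cdot\nabla\bar\sigma^1(z),
\]
which is a smooth function of $\xi$ and $(q,\nabla q,\nabla u,\nabla^2u)$. For
arbitrary values of the latter arguments, replace $h$ by the periodization of
$\sum_\alpha\eta_\alpha h$. This changes nothing when $h$ is periodic, and
Proposition \ref{prop:cell}(i) then gives the smooth dependence. Finally
$H^\tau=\tau h+O(\tau^2)$, while $\cP^\tau g^2=\bar\sigma^2-h+O(\tau)$ by
\eqref{periodize}. This proves \eqref{stress}.
\end{proof}

\subsection{Correction of the macroscopic solution}

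From now on the solution in Theorem \ref{thm} is denoted by $(u^*,q^*,\Phi^*)$, and
a star marks the objects built from it. Apply Proposition \ref{prop:macro}, with a
large fixed $s$, to
\[
\bA'=\bA,\quad\bM'=\bM,\quad\Sigma=\ve\bar\sigma^{2*},\quad
Z(t,x,q)=\ve\big(0,\ (v_\alpha^{2*}(t,x;y_\alpha),\
\nabla_\xi v^{2*}_\alpha(t,x)\,R_\alpha)_\alpha\big).
\]
For small $\ve$ we obtain a solution on $[0,T]$ with the same initial data. We call
it $(u,q)$ and let $\Phi$ be its flow. The equation for $F$ is unchanged, so
$(u,q,\Phi)$ is a state. Its derivatives up to any order that we use are bounded
uniformly in $\ve$, and
\begin{equation}\label{close}
\sup_{t\le T}\|(u-u^*,\,q-q^*,\,\Phi-\Phi^*)\|_{C^2}\le C\ve .
\end{equation}
All unstarred objects, including $z_k,Y_i,\delta_i,Q_i,e_k$, now refer to this
state. Their initial values have not changed. By \eqref{close} and Lemma
\ref{lem:stress}, $\bar\sigma^2-\bar\sigma^{2*}$ and $v^2_\alpha-v^{2*}_\alpha$ are
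$O(\ve)$. With $v_\alpha=v^1_\alpha+\ve v_\alpha^2$ we therefore have
\begin{gather}
\partial_tu+u\cdot\nabla u+\nabla p
=\dv\big(2Du+\bar\sigma^1+\ve\bar\sigma^2+O(\ve^2)\big),\label{mom}\\
\dot y_\alpha=v_\alpha(y_\alpha)+O(\ve^2),\qquad
\dot R_\alpha=\big(\nabla v_\alpha+O(\ve^2)\big)R_\alpha
\qquad\text{along each node }z_k(t).\label{kin}
\end{gather}

\subsection{Profiles attached to the true bodies}

Consider a weak solution, and an interval $[0,t_1]$ on which
\begin{equation}\label{boot}
\|e(t)\|\le c_1\ve^{3/2},\qquad\ve\le c_1 ,
\end{equation}
for a small constant $c_1$. For $i=(k,\alpha)$ we abbreviate $y_\alpha(z_k)$ to
$y_i$, and introduce coordinates that follow the true body:
\[
\xi_i(t,x)=y_i+Q_i^T\,\frac{x-X_i}\ve .
\]
They map $B_i$ exactly onto $K_\alpha^{q(z_k)}$. For a profile $g$, let
\[
\cS[g](t,x)=\sum_iQ_i\cdot g_\alpha(t,z_k,\xi_i(t,x)),
\]
where $Q\cdot g$ means $Qg$ for vectors and $QgQ^T$ for matrices.

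For each $\alpha$, the multilinear interpolant of $\ve k\mapsto\delta_{k,\alpha}$
has $H^1(\R^3/\Z^3)$ norm at most $C\|e\|$. The embedding $H^1\subset L^6$ gives
$\ve^3\sum_{k\bmod n}|\delta_{k,\alpha}|^6\le C\|e\|^6$. Hence
\begin{equation}\label{sup}
\max_ke_k\le\ve^{-3/2}\|e\|\le c_1,\qquad
\max_i|\delta_i|\le C\ve^{-1/2}\|e\|\le Cc_1\ve .
\end{equation}
We can thus fix $\rho$ so large that the ball $\Omega_k=B(z_k,\rho\ve)$ contains the
set $\Phi(\ve(k+[0,1]^3))$, the bodies $B_{k+l,\beta}$ with $|l|\le1$, and the
supports of the functions $\eta_\alpha(q(z_k),\xi_{k,\alpha}(\cdot))$. These balls
cover $\R^3$ with bounded overlap. We write $\hat e_k=\sum_{|l|\le C}e_{k+l}$, with
$C$ large and fixed. Then $\ve^3\sum_{k\bmod n}\hat e_k^2\le C\|e\|^2$.

\begin{lem}\label{lem:geom}
Assume \eqref{boot} with $c_1$ small enough.
\begin{enumerate}
\item[(i)] For $j\ne i$, the function $\eta_\alpha(q(z_k),\xi_i(\cdot))$ vanishes
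within distance $\kappa\ve/2$ of $B_j$. In particular the bodies are at least
$\kappa\ve/2$ apart.
\item[(ii)] If $g$ is a Lipschitz profile, $x\in\Omega_k$ and
$\xi=(x-z_k-\delta_{k,1})/\ve$, then
\[
\cS[g](x)=\cP^\ve g(\ve k,\xi)+O(\hat e_k).
\]
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{sup} and the bi-Lipschitz property of $\Phi$, only the indices
$j=(k+l,\beta)$ with $|l|\le C$ matter. Passing through nearest neighbours, we have
$|\delta_j-\delta_{k,\alpha}|\le C\ve\hat e_k$ for these. Consequently
\[
\frac{X_j-X_i}\ve=Fl+y_\beta-y_\alpha+O(\ve+\hat e_k),\qquad
O_j=R_\beta+O(\ve+\hat e_k),
\]
with $q$ evaluated at $z_k$. So $\xi_i(B_j)$ lies within distance $Cc_1$ of
$K_\beta^{q(z_k)}+Fl$, and (i) follows. For (ii), note that
\[
\frac{x-X_j}\ve=\xi-\lambda^\ve(\ve k,l)-y_j+\frac{\delta_{k,1}-\delta_j}\ve .
\]
Hence $\xi_j(x)=\xi-\lambda^\ve(\ve k,l)+O(\hat e_k)$. It remains to use
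$Q_j=I+O(\hat e_k)$ and to sum over $j$.
\end{proof}

\subsection{The comparison field}

The field $u+\cS[\ve\psi^1+\ve^2\psi^2]$ is almost rigid on the bodies. To make it
exactly rigid, put $P=P^1+\ve P^2$, evaluated at $z_k$, and
\[
\zeta_i(\xi)=\frac1\ve Q_i^T\big[u(X_i+\ve Q_i(\xi-y_i))-u(X_i)\big]
-\big[P(\xi)-P(y_i)\big].
\]
This field is divergence-free on $\R^3$. Any such field $\zeta$ has the vector
potential
\begin{equation}\label{poincare}
\mathcal A\zeta(\xi)=\int_0^1s\,\zeta(s\xi)\times\xi\,ds .
\end{equation}
Let $b_i=\curl(\eta_\alpha(q(z_k),\cdot)\,\mathcal A\zeta_i)$, and define
\[
U=u+\sum_iU_i,\qquad
U_i(t,x)=\ve\,Q_i\,\big(\psi^1_\alpha(z_k,\cdot)+\ve\psi_\alpha^2(z_k,\cdot)
-b_i\big)(\xi_i(t,x)).
\]

\begin{lem}\label{lem:U}
Under \eqref{boot}, the field $U$ is Lipschitz in $(t,x)$ and admissible, and
\begin{equation}\label{Ubody}
U=u(X_i)+\ve Q_i\big(v_\alpha(\xi_i)-P(y_i)\big)\qquad\text{in }B_i .
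\end{equation}
Each $U_i$ is supported in $\Omega_k$ and has zero integral. Moreover
$|U_i|\le C\ve$, $|\nabla U_i|\le C$, and
\begin{equation}\label{bbound}
\|b_i\|_{W^{1,\infty}}\le C(\ve^2+e_k),\qquad
\|\partial_tb_i\|_{L^\infty}\le C(1+|\dot\delta_i|+|\dot Q_i|).
\end{equation}
\end{lem}

\begin{proof}
Each $U_i$ is the curl of a field supported in $\Omega_k$, so it is divergence-free
with zero integral. By Lemma \ref{lem:geom}(i) it vanishes on the other bodies. In
$B_i$ it equals $\ve Q_i(\chi^1+\ve\chi^2-\zeta_i)(\xi_i)$, whereas
\[
u(x)=u(X_i)+\ve Q_i\big(\zeta_i(\xi_i)+P(\xi_i)-P(y_i)\big).
\]
Adding these gives \eqref{Ubody}, which is a rigid field.

For bounded $\xi$, the field $\zeta_i$ is a smooth function of
$(t,z_k,\delta_i,Q_i,\xi)$, with bounds uniform in $\ve$. When $\delta_i=0$ and
$Q_i=I$, it reduces to
\[
\ve^{-1}\big[u(z_k+\ve\xi)-u(z_k+\ve y_i)\big]-\big[P(\xi)-P(y_i)\big],
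\]
which is $O(\ve^2)$ in $C^1$ by Taylor's formula. This proves \eqref{bbound}. The
other assertions follow because $\psi^1,\psi^2$ are Lipschitz profiles and $X_i,O_i$
are Lipschitz in time.
\end{proof}

\section{Relative entropy estimate and proof of Theorem \ref{thm}}\label{sec:proof}

Until Section \ref{ss:concl} we work on an interval $[0,t_1]$ where \eqref{boot}
holds.

\subsection{Definition of relative entropy}

\begin{defi}
Let $w=u^\ve-U$. The relative entropy and its local dissipation are
\[
\cH=\frac12\|w\|_{L^2}^2+\frac12\|e\|^2,\qquad
d_k^2=\ve^{-3}\int_{\Omega_k}\big(|w|^2+|\nabla w|^2\big).
\]
\end{defi}

The field $w$ is admissible, $2\|Dw\|_{L^2}^2=\|\nabla w\|_{L^2}^2$, and
$\ve^3\sum_{k\bmod n}d_k^2\le C\|w\|_{H^1}^2$. Let $w_i$ be the mean of $w$ over
$B_i$, and let $W_i$ be the constant value of $\nabla w$ there. For $i=(k,\alpha)$
and $j=(k+l,\beta)$ with $|l|\le1$, both bodies lie in $\Omega_k$ and have volume
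comparable to $\ve^3$. The Cauchy--Schwarz and Poincar\'e inequalities give
\begin{equation}\label{localw}
|w_i|+|W_i|+\frac{|w_i-w_j|}\ve\le Cd_k,\qquad
\|w-w_i\|_{L^2(\Omega_k)}\le C\ve^{5/2}d_k .
\end{equation}

\subsection{Relative entropy inequality}

We treat the two parts of $\cH$ in turn.

\begin{lem}\label{lem:rel}
For almost every $t\le t_1$,
\[
\frac12\|w(t)\|_{L^2}^2+\int_0^t\|\nabla w\|_{L^2}^2
\le\frac12\|w(0)\|_{L^2}^2-\int_0^t(\cR_1+\cR_2),
\]
where, with $J_i=\partial_tU_i+u^\ve\cdot\nabla U_i$,
\begin{align*}
\cR_1&=\int_\T\Big((u^\ve-u)\cdot\nabla u+\sum_iJ_i\Big)\cdot w,\\
\cR_2&=\int_\T\big(2D(U-u)-\bar\sigma^1-\ve\bar\sigma^2+O(\ve^2)\big):\nabla w .
\end{align*}
\end{lem}

\begin{proof}
Subtract \eqref{weak} with $\varphi=U$ from \eqref{energy}, and add the time
integral of
\[
\frac12\frac d{dt}\int|U|^2=\int U\cdot(\partial_tU+u^\ve\cdot\nabla U).
\]
This gives the stated inequality with
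$\int(\partial_tU+u^\ve\cdot\nabla U)\cdot w+2DU:\nabla w$ in place of
$\cR_1+\cR_2$. Now subtract from this integral equation \eqref{mom} tested against
$w$.
\end{proof}

The next lemma shows that the dissipation controls the deformation of the array.

\begin{lem}\label{lem:e}
For almost every $t\le t_1$ and all $i=(k,\alpha)$,
\[
|\dot\delta_i|+|\dot Q_i|+|\dot e_k|\le C(d_k+\hat e_k+\ve^2).
\]
Consequently $\frac d{dt}\|e\|\le C(\|w\|_{H^1}+\|e\|+\ve^2)$.
\end{lem}

\begin{proof}
The velocity $\dot X_i$ is the mean of $u^\ve$ over $B_i$, and the mean of $\xi_i$
over $B_i$ is $y_i$. So \eqref{Ubody} yields
\[
\dot X_i=w_i+u(X_i)+\ve Q_i(v_\alpha-P)(y_i).
\]
By \eqref{kin} and the expansion $u(Y_i)=u(z_k)+\ve P(y_i)+O(\ve^3)$,
\[
\dot Y_i=u(Y_i)+\ve(v_\alpha-P)(y_i)+O(\ve^3).
\]
Therefore
\begin{equation}\label{deltadot}
\dot\delta_i=w_i+u(Y_i+\delta_i)-u(Y_i)+O\big(\ve|Q_i-I|+\ve^3\big).
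\end{equation}
If $j=(k+l,\beta)$ with $|l|\le1$, then $|Y_i-Y_j|\le C\ve$, and so
\[
\big|u(Y_i+\delta_i)-u(Y_i)-u(Y_j+\delta_j)+u(Y_j)\big|
\le C\big(|\delta_i-\delta_j|+\ve|\delta_i|\big).
\]
Together with \eqref{deltadot} and \eqref{localw}, this bounds $|\dot\delta_i|$ and
$\ve^{-1}|\dot\delta_i-\dot\delta_j|$ by $C(d_k+\hat e_k+\ve^2)$.

For the orientations, \eqref{Ubody} shows that
$\dot O_iO_i^T=W_i+Q_i\nabla v_\alpha Q_i^T$. By \eqref{kin},
\[
\dot Q_i=\dot O_iO_i^TQ_i-Q_i\dot R_\alpha R_\alpha^T=W_iQ_i+O(\ve^2).
\]
We have now bounded the derivative of each entry of the vector whose Euclidean norm
is $e_k$. Summing over $k$ gives the last assertion.
\end{proof}

\subsection{Relative entropy estimate}

\begin{prop}\label{prop:est}
If \eqref{boot} holds on $[0,t_1]$ with $c_1$ small enough, then
\[
\operatorname*{ess\,sup}_{t\le t_1}\cH(t)+\int_0^{t_1}\|\nabla w\|_{L^2}^2
\le C\big(\cH(0)+\ve^4\big),
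\]
with $C$ independent of $t_1\le T$.
\end{prop}

\begin{proof}
\emph{The inertial term.} We have
\[
(\partial_t+u^\ve\cdot\nabla)\xi_i=\dot y_i+\dot Q_i^T\,\frac{x-X_i}\ve
+Q_i^T\,\frac{u^\ve-\dot X_i}\ve .
\]
Since $\dot X_i$ is the mean of $w+U$ over $B_i$ and $|\nabla U|\le C$, we also have
$|u^\ve-\dot X_i|\le|w-w_i|+C\ve$ in $\Omega_k$. Lemmas \ref{lem:U} and \ref{lem:e}then give
\[
|J_i|\le C\ve\big(1+|\dot\delta_i|+|\dot Q_i|\big)+C|w-w_i|
\le C\ve(1+d_k)+C|w-w_i| .
\]
By \eqref{localw}, $\|J_i\|_{L^2}\le C\ve^{5/2}(1+d_k)$. Moreover $\int J_i=0$,
because $\int U_i=0$ at all times and $\dv u^\ve=0$. This gains a factor $\ve$:
\[
\Big|\int J_i\cdot w\Big|=\Big|\int J_i\cdot(w-w_i)\Big|\le C\ve^5(1+d_k)d_k .
\]
In the same way we may subtract from $(\nabla u)^Tw$ its mean over $\Omega_k$, and
obtain
\[
\Big|\int(U_i\cdot\nabla u)\cdot w\Big|
\le C\|U_i\|_{L^2}\,\ve\,\|w\|_{H^1(\Omega_k)}\le C\ve^5d_k .
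\]
Write $u^\ve-u=w+\sum_iU_i$ and sum over one period. We find
\begin{equation}\label{R1}
|\cR_1|\le C\|w\|_{L^2}^2+C\ve^2\big(\|w\|_{H^1}+\|w\|_{H^1}^2\big).
\end{equation}

\emph{The viscous term.} By the definition of $U$,
\[
2D(U-u)=\cS[2D\psi^1+2\ve D\psi^2]-2\sum_iQ_i\,Db_i(\xi_i)\,Q_i^T .
\]
By \eqref{bbound}, the last sum has $L^2$ norm at most $C(\ve^2+\|e\|)$.

In $\cR_2$ we may replace $2D\psi^1$ and $2D\psi^2$ by $g^1$ and $g^2$. Indeed,
consider the two extra terms in \eqref{psig}, once attached to the body $B_i$. The
term $\eta_\alpha\Lambda$ becomes a scalar function times $I$, plus a symmetric
matrix supported in $B_i$. It is pointwise orthogonal to $\nabla w$, since $w$ is
admissible. The term $\dv(\eta_\alpha\Gamma)$ becomes a compactly supported $L^2$
matrix field whose divergence vanishes, since $\Gamma$ is skew. Its integral against
$\nabla w$ is zero.

The profiles $g^1,g^2$ are smooth. So Lemma \ref{lem:geom}(ii) and \eqref{stress}
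give, for $x\in\Omega_k$,
\begin{align*}
\cS[g^1+\ve g^2](x)
&=\bar\sigma^1(x-\delta_{k,1})+\ve\bar\sigma^2(z_k)+O(\ve^2+\hat e_k)\\
&=\bar\sigma^1(x)+\ve\bar\sigma^2(x)+O(\ve^2+\hat e_k).
\end{align*}
It follows that
\begin{equation}\label{R2}
|\cR_2|\le C\big(\ve^2+\|e\|\big)\|\nabla w\|_{L^2}.
\end{equation}

\emph{Closing the estimate.} Insert \eqref{R1} and \eqref{R2} in Lemma
\ref{lem:rel}. Add the last inequality of Lemma \ref{lem:e}, multiplied by $\|e\|$
and integrated in time. For small $\ve$, Young's inequality leads to
\[
\cH(t)+\frac12\int_0^t\|\nabla w\|_{L^2}^2\le\cH(0)+C\int_0^t\big(\cH+\ve^4\big)
\]
for almost every $t\le t_1$. Gr\"onwall's lemma ends the proof.
\end{proof}

\subsection{Conclusion -- Proof of Theorem \ref{thm}}\label{ss:concl}

Fix $c_1$ as above and take $c<c_1$. Hypothesis \eqref{hyp} forces $\ve\le c^2$, so
\eqref{boot} holds at $t=0$ with strict inequalities. For
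$x\in\Phi_0(\ve(k+[0,1)^3))$, Lemma \ref{lem:geom}(ii), \eqref{periodize} and
\eqref{bbound} give
\[
U(0,x)-u_0(x)=\ve\chi^1\Big(z_k,\frac{x-z_k-\delta_{k,1}}\ve\Big)
+O(\ve^2+\ve\hat e_k)=\ve\chi_0^\ve(x)+O(\ve^2+\hat e_k).
\]
Hence $\cH(0)\le C\theta^2$. The same formula shows that the admissible field
$u_0^\ve=U(0)$ gives $\theta\le C\ve^2$ when $e(0)=0$.

Let $[0,t_1]\subset[0,T']$ be the largest interval on which \eqref{boot} holds. The
bodies are disjoint there by Lemma \ref{lem:geom}. Since $\|e\|$ is continuous,
Proposition \ref{prop:est} gives
\[
\sup_{t\le t_1}\|e(t)\|+\|w\|_{L^\infty(0,t_1;L^2)}\le C_2\theta\le C_2c\,\ve^{3/2},
\]
where $C_2$ does not depend on $c$. Choose $c$ so that $C_2c\le c_1/2$ and
$c\le\kappa/2$. Then $t_1=T'$, for otherwise \eqref{boot} would extend beyond $t_1$
by continuity. The separation of the bodies is now Lemma \ref{lem:geom}(i).

By \eqref{close} and Lemma \ref{lem:U},
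$\|u^\ve-u^*\|_{L^2}\le\|w\|_{L^2}+C\ve\le C\ve$. By \eqref{close} and \eqref{sup},
$|X_i-\Phi^*(t,\ve k)|\le|\delta_i|+C\ve\le C\ve$. This is \eqref{conv1}. Finally,
by \eqref{close} again, the left-hand side of \eqref{conv2} is at most
$C(e_k+\ve)\le C\ve^{-3/2}\theta$. \qed

\subsection{Proof of Corollary \ref{cor}}

For balls, the rotations $R_\alpha$ affect neither $\bA$ nor the other components of
$\bM$. They are recovered afterwards from a linear equation, so we drop them. Let
$\bM_0(q)L=(LF,(Ly_\alpha)_\alpha)$. System \eqref{macro} with coefficients
$(I,\bM_0)$ has a smooth solution on $[0,T]$. Its points $y_\alpha+Fl$ remain
distinct, since along a trajectory they all follow the same linear flow. Let $\cK$
be a compact neighbourhood of its range in which these points are at least $5\kappa$
apart, and let $2r<\kappa$. We take $|E|=1$.

\emph{Existence.} In the change of variables of Appendix \ref{app:cell}, the maps
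$\Xi_\mu$ can be chosen independent of $r$, and equal to translations on the balls
of radius $\kappa$ about the centres. The constraint $D\chi=-E$ has a
divergence-free lifting supported in the balls of radius $2r$, of $H^1$ norm
$O(r^{3/2})$. After the change of variables this lifting does not depend on $q$, and
the bilinear form is smooth in $q$ and coercive, uniformly in $r$. So the
transformed corrector and each of its $q$-derivatives are $O(r^{3/2})$ in $H^1$. Now
\begin{equation}\label{Aid}
\bA(q)E:E=1+\frac1{\det F}\int_{\T_F}|D\chi_{q,E}|^2 ,
\end{equation}
and, by $H^1\subset L^6$, the mean of a field over a ball of radius $r$ is at most
$Cr^{-1/2}$ times its $H^1$ norm. Thus $\bA-I=O(r^3)$ and $\bM-\bM_0=O(r)$ in every
$C^s(\cK)$. Proposition \ref{prop:macro} gives a solution $(u,q)$ of \eqref{macro}
on $[0,T]$, with bounds uniform in $r$. It also gives a solution of
\eqref{einstein}: take the coefficients $((1+\frac52\phi)I,\bM_0)$, with
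$\phi=\frac{4\pi}3mr^3/\det F$, and note that $\det F$ is transported.

\emph{Expansion of $\bA$.} We recall the classical disturbance $V$ created by one
ball in a strain \cite{Ein}, \cite[\S4.11]{Bat}. It equals $-E\xi$ for $|\xi|\le r$
and solves the Stokes system outside, with no net force or torque. Its derivatives of
order $j$ are $O(r^3|\xi|^{-2-j})$, its pressure is $O(r^3|\xi|^{-3})$, and
$\int_{\R^3}|DV|^2=\frac52\cdot\frac{4\pi}3r^3$.

Truncate $V$ in the shell $\kappa<|\xi|<2\kappa$, keeping it divergence-free and
$O(r^3)$ in $C^2$ there. Let $\tilde\chi$ be the sum of its translates to the points
$y_\alpha+Fl$. Then
\[
\frac1{\det F}\int_{\T_F}|D\tilde\chi|^2=\frac52\phi+O(r^6),\qquad
\Big|\int_{\T_F}D\tilde\chi:D\varphi\Big|\le Cr^3\|D\varphi\|_{L^2}
\quad(\varphi\in\cV_q).
\]
Take $\varphi=\tilde\chi-\chi_{q,E}$. Since $D\varphi$ is orthogonal to
$D\chi_{q,E}$, we get $\|D\varphi\|_{L^2}\le Cr^3$ and
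$\|D\chi_{q,E}\|_{L^2}^2=\|D\tilde\chi\|_{L^2}^2+O(r^6)$. By \eqref{Aid},
$\bA=(1+\frac52\phi)I+O(r^6)$.

\emph{Comparison.} The differences $\tilde u=u-u_E$ and $\tilde\phi=\phi-\phi_E$
vanish initially, and satisfy
\begin{gather*}
\frac12\frac d{dt}\|\tilde u\|_{L^2}^2+\|\nabla\tilde u\|_{L^2}^2
\le C\|\tilde u\|_{L^2}^2
+C\big(r^6+\|\tilde\phi\|_{L^2}\big)\|\nabla\tilde u\|_{L^2},\\
\frac d{dt}\|\tilde\phi\|_{L^2}\le Cr^3\|\tilde u\|_{L^2}.
\end{gather*}
Hence $\|\tilde u\|_{L^2}\le Cr^6$, and \eqref{conv1} completes the proof. \qed

\appendix

\section{Proof of Proposition \ref{prop:cell}}\label{app:cell}

\emph{The corrector.} We use the cut-offs $\eta_\alpha$ of Section \ref{ss:local}
and the potential \eqref{poincare}. If the fields $\zeta_\alpha$ are smooth and
divergence-free on $\R^3$, the periodization of
$\sum_\alpha\curl(\eta_\alpha\mathcal A\zeta_\alpha)$ is divergence-free and equals
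$\zeta_\alpha$ on $K^q_\alpha$. Let $\chi_0$ be this extension for
$\zeta_\alpha=-P$. The form
\[
\mathfrak a(\chi,\varphi)=2\int D\chi:D\varphi+\int\chi\cdot\int\varphi
\]
is coercive on the divergence-free fields of $H^1(\T_F)$. The Lax--Milgram theorem
gives a unique $\chi\in\chi_0+\cV_q$ with
$\mathfrak a(\chi,\varphi)=-\int h:\nabla\varphi$ for all $\varphi\in\cV_q$. Testing
with constants shows that $\chi$ has zero mean.

\emph{The stress.} The fluid part of $\T_F$ is a connected smooth domain. There
$\chi$ solves a Stokes system with smooth source and polynomial boundary values. So
$\chi$ and its pressure $\pi$ are smooth up to the boundary \cite[Chapter IV]{Gal}.
Normalize $\pi$ to have zero mean and extend it by zero. The functional
\[
\ell(\varphi)=\int_{\T_F}(2D\chi+h-\pi I):\nabla\varphi,\qquad\varphi\in H^1(\T_F),
\]
vanishes on $\cV_q$ and on fields that are zero in the bodies. By the extension
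above, it vanishes on all fields that are rigid in the bodies. Korn's inequality in
each body then bounds $|\ell(\varphi)|$ by a constant times the $L^2$ norm of
$D\varphi$ on the bodies. By the Riesz theorem, $\ell(\varphi)=-\int S:D\varphi$ for
a unique $S$ that is a symmetric gradient in each body and zero elsewhere.

Hence $\sigma=2D\chi+h-\pi I+S$ is divergence-free. Add a constant to $\pi$ on the
whole torus so that the mean $\bar\sigma$ of $\sigma$ is traceless. Then
\eqref{potentials} holds with
\[
A=-\curl\Delta^{-1}\chi,\qquad
\Gamma_{abc}=\partial_c\Delta^{-1}(\sigma-\bar\sigma)_{ab}
-\partial_b\Delta^{-1}(\sigma-\bar\sigma)_{ac}.
\]

\emph{Proof of (ii).} In this case the equation for $\chi$ is the Euler--Lagrange
equation of \eqref{defA}, and $\sigma$ is symmetric. Let $E'$ be traceless and
symmetric, and let $\chi'=\chi_{q,E'}$. Then $\Lambda:(E'+D\chi')=0$ pointwise. With
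$\langle\cdot\rangle$ denoting the mean,
\[
\bar\sigma:E'=\langle\sigma:(E'+D\chi')\rangle=2\langle D\chi:(E'+D\chi')\rangle
=2(\bA(q)-I)E:E' .
\]

\emph{Proof of (i).} Fix a parameter $\mu_0$, with microstructure $q^0$. For $\mu$
near $\mu_0$, let $\gamma_\alpha$ be the rigid motion
$\xi\mapsto y_\alpha+R_\alpha(R_\alpha^0)^T(\xi-y_\alpha^0)$, and set
\[
\Xi_\mu(\xi)=\sum_{l,\alpha}\eta_\alpha(q^0,\xi-F^0l)\,
\big(\gamma_\alpha(\xi-F^0l)+Fl\big).
\]
This map is smooth in $(\mu,\xi)$ and is the identity at $\mu_0$. It is thus a
diffeomorphism $\T_{F^0}\to\T_F$, equal to $\gamma_\alpha$ near $K_\alpha^{q^0}$.
The Piola transform
\[
\varphi\mapsto\big((\det\nabla\Xi_\mu)^{-1}\nabla\Xi_\mu\,\varphi\big)\circ\Xi_\mu^{-1}
\]
maps $\cV_{q^0}$ onto $\cV_q$. It turns the problem for $\chi$ into a coercive
problem on a fixed space, with form and data smooth in $\mu$. So $\chi\circ\Xi_\mu$
is smooth in $\mu$ with values in $H^1$, and each $v_\alpha$ is smooth in $\mu$.

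Pulled back to the fixed fluid domain, the Stokes system has coefficients, source
and boundary values that are smooth in $\mu$. It is uniquely solvable in every
Sobolev space $H^s$, $s\ge2$, up to the constant in the pressure. Therefore
$(\chi,\pi)\circ\Xi_\mu$ is smooth in $(\mu,\xi)$ up to the boundary of that domain.
Since $\chi$ is continuous in $\xi$ and polynomial in the bodies, it is locally
Lipschitz in $(\mu,\xi)$. The pulled-back functional $\ell$ is smooth in $\mu$. So
$S\circ\Xi_\mu$ is smooth in $\mu$ with values in $L^2$, and $\bar\sigma$ is smooth.
Finally, pull back the Poisson equations that define $A$ and $\Gamma$. Their
solutions are smooth in $\mu$ with values in $H^2$. Interior regularity, applied to
each $\mu$-derivative, gives the joint smoothness outside the bodies. \qed

\section{Proof of Proposition \ref{prop:macro}}\label{app:macro}

Using a retraction onto $\cQ$ and a cut-off, extend the coefficients from a
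neighbourhood of the relevant compact set to the ambient Euclidean space, keeping
$\bA'\ge I$ and all derivatives bounded. Write $|\cdot|_s$ for the $H^s$ norm,
$s\ge3$. We use the Moser inequalities \cite[Chapter 2]{Maj}: for a multi-index
$\gamma$ with $|\gamma|\le s$,
\begin{gather*}
|fg|_s\le C\big(\|f\|_\infty|g|_s+|f|_s\|g\|_\infty\big),\qquad
|\mathcal N(f)|_s\le C(\mathcal N,\|f\|_\infty)(1+|f|_s),\\
\|[\partial^\gamma,f]g\|_{L^2}\le C\big(\|\nabla f\|_\infty|g|_{s-1}
+|f|_s\|g\|_\infty\big),
\end{gather*}
where $\mathcal N$ is any smooth function.

\emph{Existence.} Apply $\partial^\gamma$ to \eqref{pert} and test with
$\partial^\gamma(u',q')$. The viscous term controls $|\nabla u'|_s^2$. This absorbs
the factor $|\nabla u'|_s$ in the contributions of
$[\partial^\gamma,\bA'(q')]Du'$, of $\Sigma$ and of $\bM'(q')\nabla u'$. We obtain
\[
\frac d{dt}|(u',q')|_s^2+|\nabla u'|_s^2
\le C_s\big(\|(u',q')\|_{W^{1,\infty}}\big)\big(1+|(u',q')|_s^2\big).
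\]
The same estimate holds for the Fourier--Galerkin approximations. By compactness
there is a local solution, which stays smooth as long as its $H^3$ norm is bounded.
Along trajectories, $q'$ solves a differential equation tangent to $\cQ$. It
therefore remains in $\cQ$ while it is in the region where the coefficients were not
cut off.

\emph{Stability and uniqueness.} The differences $\tilde u=u'-u$ and $\tilde q=q'-q$
satisfy
\begin{align*}
\partial_t\tilde u+u'\cdot\nabla\tilde u+\nabla\tilde p
-\dv\big(2\bA'(q')D\tilde u\big)
&=-\tilde u\cdot\nabla u+\dv\big(2(\bA'(q')-\bA(q))Du+\Sigma\big),\\
\partial_t\tilde q+u'\cdot\nabla\tilde q-\bM'(q')\nabla\tilde u
&=-\tilde u\cdot\nabla q+(\bM'(q')-\bM(q))\nabla u+Z .
\end{align*}
While $|(\tilde u,\tilde q)|_s\le1$, the two differences of coefficients are bounded
in $H^s$ by $C(|\tilde q|_s+\vartheta)$. Since $(u,q)$ is bounded in $H^{s+1}$, the
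same computation gives
\[
\frac d{dt}|(\tilde u,\tilde q)|_s^2\le C\big(|(\tilde u,\tilde q)|_s^2+\vartheta^2\big).
\]
For small $\vartheta$, Gr\"onwall's lemma and continuity show that $(u',q')$ exists
on $[0,T]$ and stays within $C\vartheta$ of $(u,q)$. In particular it never reaches
the cut-off, and $q'$ stays in $\cK$. The case $\vartheta=0$ gives uniqueness. \qed

\begin{thebibliography}{99}\small
\bibitem{AZB} P.~M. Adler, M. Zuzovsky, H. Brenner, Spatially periodic suspensions of
convex particles in linear shear flows. II. Rheology, \emph{Int. J. Multiphase Flow}
11 (1985).
\bibitem{Bat} G.~K. Batchelor, \emph{An Introduction to Fluid Dynamics}, Cambridge
University Press, 1967.
\bibitem{BFRZ} M. Bravin, E. Feireisl, A. Roy, A. Zarnescu, On the collective effect of
a large system of heavy particles immersed in a Newtonian fluid, arXiv:2407.08595.
\bibitem{CST} C. Conca, J. San Mart\'in, M. Tucsnak, Existence of solutions for the
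equations modelling the motion of a rigid body in a viscous fluid, \emph{Comm. PDE}
25 (2000).
\bibitem{CFF} J. Crevat, G. Faye, F. Filbet, Rigorous derivation of the nonlocal
reaction-diffusion FitzHugh--Nagumo system, \emph{SIAM J. Math. Anal.} 51 (2019).
\bibitem{Daf} C.~M. Dafermos, The second law of thermodynamics and stability,
\emph{Arch. Ration. Mech. Anal.} 70 (1979).
\bibitem{DE} B. Desjardins, M.~J. Esteban, On weak solutions for fluid-rigid structure
interaction: compressible and incompressible models, \emph{Comm. PDE} 25 (2000).
\bibitem{DiP} R.~J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws,
\emph{Indiana Univ. Math. J.} 28 (1979).
\bibitem{DG1} M. Duerinckx, A. Gloria, Corrector equations in fluid mechanics:
effective viscosity of colloidal suspensions, \emph{Arch. Ration. Mech. Anal.} 239
(2021).
\bibitem{DG2} M. Duerinckx, A. Gloria, Quantitative homogenization theory for random
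suspensions in steady Stokes flow, \emph{J. \'Ec. polytech. Math.} 9 (2022).
\bibitem{EM} W. E, P. Ming, Cauchy--Born rule and the stability of crystalline solids:
dynamic problems, \emph{Acta Math. Appl. Sin. Engl. Ser.} 23 (2007).
\bibitem{Ein} A. Einstein, Eine neue Bestimmung der Molek\"uldimensionen, \emph{Ann.
Phys.} 19 (1906); correction, 34 (1911).
\bibitem{Fei} E. Feireisl, On the motion of rigid bodies in a viscous incompressible
fluid, \emph{J. Evol. Equ.} 3 (2003).
\bibitem{FRZ} E. Feireisl, A. Roy, A. Zarnescu, On the motion of several small rigid
bodies in a viscous incompressible fluid, \emph{J. Math. Pures Appl.} 175 (2023).
\bibitem{FK} A. Figalli, M.-J. Kang, A rigorous derivation from the kinetic
Cucker--Smale model to the pressureless Euler system with nonlocal alignment,
\emph{Anal. PDE} 12 (2019).
\bibitem{Gal} G.~P. Galdi, \emph{An Introduction to the Mathematical Theory of the
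Navier--Stokes Equations}, 2nd ed., Springer, 2011.
\bibitem{GH} D. G\'erard-Varet, R.~M. H\"ofer, Mild assumptions for the derivation of
Einstein's effective viscosity formula, \emph{Comm. PDE} 46 (2021).
\bibitem{HM} B.~M. Haines, A.~L. Mazzucato, A proof of Einstein's effective viscosity
for a dilute suspension of spheres, \emph{SIAM J. Math. Anal.} 44 (2012).
\bibitem{HW} M. Hillairet, D. Wu, Effective viscosity of a polydispersed suspension,
\emph{J. Math. Pures Appl.} 138 (2020).
\bibitem{Hof} R.~M. H\"ofer, Sedimentation of inertialess particles in Stokes flows,
\emph{Comm. Math. Phys.} 360 (2018).
\bibitem{HS} R.~M. H\"ofer, R. Schubert, The influence of Einstein's effective
viscosity on sedimentation at very small particle volume fraction, \emph{Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire} 38 (2021).
\bibitem{JO} P.-E. Jabin, F. Otto, Identification of the dilute regime in particle
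sedimentation, \emph{Comm. Math. Phys.} 250 (2004).
\bibitem{JKO} V.~V. Jikov, S.~M. Kozlov, O.~A. Oleinik, \emph{Homogenization of
Differential Operators and Integral Functionals}, Springer, 1994.
\bibitem{LSP} T. L\'evy, E. Sanchez-Palencia, Suspension of solid particles in a
Newtonian fluid, \emph{J. Non-Newtonian Fluid Mech.} 13 (1983).
\bibitem{Maj} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws
in Several Space Variables}, Springer, 1984.
\bibitem{Mec} A. Mecherbet, Sedimentation of particles in Stokes flow, \emph{Kinet.
Relat. Models} 12 (2019).
\bibitem{NS} B. Niethammer, R. Schubert, A local version of Einstein's formula for the
effective viscosity of suspensions, \emph{SIAM J. Math. Anal.} 52 (2020).
\bibitem{NK} K.~C. Nunan, J.~B. Keller, Effective viscosity of a periodic suspension,
\emph{J. Fluid Mech.} 142 (1984).
\bibitem{Str} G. Strang, Accurate partial difference methods. II. Non-linear problems,
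\emph{Numer. Math.} 6 (1964).
\bibitem{WP} D. Wiedemann, M.~A. Peter, Homogenisation of the Stokes equations for
evolving microstructure, \emph{J. Differential Equations} 396 (2024).
\end{thebibliography}
\end{document}
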